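\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=28mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}

\title{The rational connectedness of the moduli spaces of Kummer surfaces via the orders of Jacobi forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we determine all primes $p$ for which the moduli space $\K_p$ of the Kummer surfaces of $(1,p)$-polarized Abelian surfaces is uniruled.
They are the primes $p\leq 163$ and $p=179,181,191,193,199,211,229,241$.
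For each of these $46$ primes, we prove that $\K_p$ is rationally connected.
This is a three-dimensional counterpart of Ogg's list of the modular curves $X_0^+(p)$ of genus $0$.
We also prove that the first two spaces outside the list, $\K_{167}$ and $\K_{173}$, have Kodaira dimension $0$.
\end{abstract}

\section*{Introduction}

Let $\Gamma_p^+$ be the paramodular group of prime level $p$ extended by the Fricke involution.
By Gritsenko and Hulek \cite{GH1}, the Siegel modular threefold $\K_p=\Gamma_p^+\backslash\HH_2$ is the moduli space of the Kummer surfaces attached to $(1,p)$-polarized Abelian surfaces.
Through the period mapping, it is also the moduli space of the $K3$ surfaces polarized by the lattice $\langle 2p\rangle\oplus E_8(-1)\oplus E_8(-1)$.

The corresponding object in dimension one is the quotient $X_0^+(p)$ of the modular curve $X_0(p)$ by the Fricke involution.
Ogg \cite{Ogg} showed that it has genus $0$ exactly for $p\leq31$ and $p=41,47,59,71$.
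These are the primes for which every supersingular $j$-invariant lies in $\mathbb{F}_p$.

For $\K_p$, the geometric genus is well understood.
Gritsenko, Poor and Yuen \cite{GPY} and Gritsenko and Wang \cite{GW} constructed canonical forms, the first one for $p=167$.
Ibukiyama \cite{Ibu1} proved that the geometric genus is $0$ exactly for the primes in
$$
\mathcal{P}=\{p\mid p\leq163\}\cup\{179,181,191,193,199,211,229,241\}.
$$
However, a threefold of geometric genus $0$ may even be of general type, and much less is known about the rational curves on $\K_p$.
For $p\leq11$, the space $\K_p$ is unirational, because the moduli space of $(1,p)$-polarized Abelian surfaces is so (see Gross and Popescu \cite{GP}).
This argument is not available for any $p\geq13$, by Gritsenko \cite{Gr}.
Gritsenko and Wang \cite[Introduction]{GW} expect a long list of rational or unirational moduli spaces of Kummer surfaces.
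The one further case which they record is the uniruledness for the composite level $21$, proved in \cite{GH2}.
There are general numerical criteria for the uniruledness of orthogonal modular varieties (\cite{GH2}, Barros \cite{Ba}), but we know of no result on the rational connectedness of $\K_p$ for a prime $p\geq 13$.

In this paper, we prove that
$$
\K_p \text{ is rationally connected}\iff \K_p \text{ is uniruled}\iff p\in\mathcal{P}.
$$
So, for prime levels, we obtain the complete list for these two properties.
We do not decide whether the new members of the list are unirational.

Our method is to restrict differential forms to the boundary, and then to modular curves in the boundary.
It uses the following known ideas.
The vanishing of pluricanonical forms along boundary divisors and along mirrors of reflections is the starting point of Tai \cite{Tai} and of Gritsenko, Hulek and Sankaran \cite{GHSa}.
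Spaces of paramodular forms of a fixed weight are bounded through their Fourier--Jacobi coefficients by Breeding, Poor and Yuen \cite{BPY}, and slopes of orthogonal modular forms are bounded in this way by Li and Wang \cite{LW}.
The order function of a Jacobi form is due to Gritsenko, Skoruppa and Zagier \cite{GSZ}.
We combine the conditions from the boundary and from the mirrors in a single estimate for the mean value of this function.
The estimate is uniform in the weight, and it applies also to the tensors coming from a fibration over a surface.

In Section 1, we recall the threefold $\K_p$, its boundary and the order function.
The mean value of the order function of a Jacobi form of weight $k$ is at most $k/12$ (Lemma \ref{mean}).

In Section 2, we study differential forms on $\K_p$.
If $\K_p$ is not rationally connected, we obtain a Jacobi form of small weight whose Fourier exponents satisfy an infinite system of linear inequalities (Theorem \ref{reduction}).

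In Section 3, we turn these inequalities into a lower bound for the mean value.
This gives an elementary criterion for the rational connectedness (Theorem \ref{criterion}).

In Section 4, we apply the criterion and obtain the classification (Theorem \ref{main}).
For $p=167$ and $173$, the upper and lower bounds coincide, and this determines the Kodaira dimension (Theorem \ref{zero}).

\section{Preliminaries}

We work over $\CC$ and write $\e(w)=\exp(2\pi\sqrt{-1}\,w)$.
Birational properties of a variety are those of its smooth projective models.

\subsection{The modular threefold $\K_t$}

Let $t$ be a positive integer. The paramodular group
$$
\Gamma_t=Sp(4,\mathbb{Q})\cap
\begin{pmatrix}
\ZZ&t\ZZ&\ZZ&\ZZ\\ \ZZ&\ZZ&\ZZ&t^{-1}\ZZ\\ \ZZ&t\ZZ&\ZZ&\ZZ\\ t\ZZ&t\ZZ&t\ZZ&\ZZ
\end{pmatrix}
$$
acts on the Siegel upper half space $\HH_2$.
We identify a vector $Z=(\tau,z,\sigma)$ with the symmetric matrix
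$\left(\begin{smallmatrix}\tau&z\\ z&\sigma/t\end{smallmatrix}\right)$.
Set
$$
N=\ZZ^3,\qquad Q(Z)=\tau\sigma-tz^2,\qquad
C=\{Z\in\RR^3\mid Q(Z)>0,\ \tau>0\}.
$$
Then $\HH_2=\RR^3+\sqrt{-1}\,C$, and $\Gamma_t$ contains the translations by $N$.
Let $\Gamma_t^+$ be the group generated by $\Gamma_t$ and the Fricke involution $(\tau,z,\sigma)\mapsto(\sigma,z,\tau)$, and put
$$
\K_t=\Gamma_t^+\backslash\HH_2 .
$$
For a composite $t$, the moduli space of Kummer surfaces is a finite quotient of $\K_t$ (see \cite{GH1}).

The group $\Gamma_t$ contains the Jacobi group. It is generated by $N$ and the transformations
\begin{equation}\label{jacobi}
\begin{aligned}
(\tau,z,\sigma)&\mapsto\Big(\frac{a\tau+b}{c\tau+d},\ \frac{z}{c\tau+d},\ \sigma-\frac{tcz^2}{c\tau+d}\Big),
\qquad \begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL(2,\ZZ),\\
(\tau,z,\sigma)&\mapsto(\tau,\ z+\tau,\ \sigma+2tz+t\tau).
\end{aligned}
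\end{equation}

\begin{df}
A vector $v=(x,y,h)\in N$ is called a positive root if $Q(v)=-1$ and $x>0$.
For such $v$, we set
$$
\alpha_v(Z)=h\tau-2tyz+x\sigma,\qquad s_v(Z)=Z+\alpha_v(Z)v.
$$
\end{df}

We have $\alpha_v(v)=-2$. So, $s_v$ is a reflection and $\alpha_v\circ s_v=-\alpha_v$.

\begin{lem}\label{refl}
For every positive root $v$, the transformation $s_v$ of $\HH_2$ belongs to $\Gamma_t^+$.
\end{lem}

\begin{proof}
Set
$$
U_1=\begin{pmatrix}x&-ty\\ y&-h\end{pmatrix},\qquad
U_0=\begin{pmatrix}0&\sqrt t\\ 1/\sqrt t&0\end{pmatrix}.
$$
Since $\det U_1=1$, the mapping $Z\mapsto U_1Z\,{}^tU_1$ belongs to $\Gamma_t$.
The mapping $Z\mapsto U_0Z\,{}^tU_0$ is the Fricke involution.
A direct calculation gives $s_v(Z)=(U_1U_0)Z\,{}^t(U_1U_0)$.
\end{proof}

Next, we recall the boundary of a toroidal compactification (\cite{AMRT}, Chapter III).
Let $v\in N$ be a primitive vector such that $v\in C$ or $v=v_\infty:=(0,0,1)$.
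Take a basis $v,v',v''$ of $N$, write $Z=w_1v+w_2v'+w_3v''$ and put $q_v=\e(w_1)$.
For a suitable open ball $U$ in the $(w_2,w_3)$-space and a small $\epsilon>0$, we have a natural mapping $\{0<|q_v|<\epsilon\}\times U\rightarrow\K_t$.
Choose an admissible cone decomposition containing the ray through $v$.
The associated compactification $\overline{\K}_t$ is normal, and the above mapping extends to a holomorphic mapping
\begin{equation}\label{chart}
\{|q_v|<\epsilon\}\times U\rightarrow\overline{\K}_t .
\end{equation}
The image of $\{0\}\times U$ lies in a boundary divisor $D_v$ and contains an open subset of it.
If $v\in C$, then $D_v$ is the image of a complete toric surface.
If $v=v_\infty$, then $D_v$ is dominated by $(SL(2,\ZZ)\ltimes\ZZ^2)\backslash(\HH\times\CC)$, which is fibred over the $j$-line with general fibre $E/\{\pm1\}\simeq\mathbb{P}^1$.
In both cases, \emph{the surface $D_v$ is uniruled}.

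We use the following two results.

\begin{thm}[Ibukiyama \cite{Ibu1}]\label{ibu}
Let $p$ be a prime. The space $S_3(\Gamma_p^+)$ of cusp forms of weight $3$ is zero if and only if $p\in\mathcal{P}$.
\end{thm}

By Freitag's extension theorem \cite{Fr}, every $F\in S_3(\Gamma_p^+)$ defines a holomorphic $3$-form $F\,d\tau\wedge dz\wedge d\sigma$ on a smooth projective model of $\K_p$.
Hence,
\begin{equation}\label{pg}
p_g(\K_p)>0\qquad(p\notin\mathcal{P}).
\end{equation}

\begin{thm}\label{mrc}
Let $X$ be a smooth projective threefold which is not rationally connected.
Then there are a smooth projective variety $R$ with $1\leq\dim R\leq3$, a dominant rational mapping $X\dashrightarrow R$ and an integer $m\geq1$ such that $H^0(R,mK_R)\neq0$.
\end{thm}

Here, $R$ is the base of the maximal rationally connected fibration (\cite{Ca}, \cite{KMM}).
It is not uniruled by Graber, Harris and Starr \cite{GHSt}.
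A non-uniruled variety of dimension at most $3$ has a non-zero plurigenus (see \cite{Ko} for dimension $3$).

\subsection{The order function of a Jacobi form}

Let $\phi(\tau,z)=\sum c(n,r)\e(n\tau+rz)$ be a non-zero holomorphic Jacobi form of weight $k$ and index $M\geq1$ in the sense of \cite{EZ}.
Following \cite{GSZ}, we set
$$
\ord_\phi(\beta)=\min\{n+r\beta+M\beta^2\mid c(n,r)\neq0\}\qquad(\beta\in\RR).
$$
Since $c(n,r)\ne0$ implies $4nM\geq r^2$, the minimum exists and $\ord_\phi\geq0$.
The function
\begin{equation}\label{concave}
g_\phi(\beta)=\ord_\phi(\beta)-M\beta^2
\end{equation}
is a minimum of affine functions. So, it is concave and continuous.
From $c(n,r)=(-1)^kc(n,-r)=c(n+r+M,r+2M)$, we have $\ord_\phi(1-\beta)=\ord_\phi(\beta)$.
We put
$$
I(\phi)=\int_0^1\ord_\phi(\beta)\,d\beta=2\int_0^{1/2}\ord_\phi(\beta)\,d\beta .
$$
The next lemma comes from the classical restriction of a Jacobi form to torsion sections (\cite{EZ}, Theorem 1.3). We include a proof.

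\begin{lem}\label{mean}
It holds that $I(\phi)\leq k/12$.
\end{lem}

\begin{proof}
Take $\tau_0$ such that $\phi(\tau_0,z)\not\equiv0$. This function has finitely many zeros modulo $\ZZ\tau_0+\ZZ$.
So, for every large prime $\ell$, it does not vanish at any point of exact order $\ell$. Then,
$$
P(\tau)=\prod_{\substack{0\leq a,b<\ell\\ (a,b)\neq(0,0)}}
\e\Big(\frac{Ma^2}{\ell^2}\tau\Big)\,\phi\Big(\tau,\frac{a\tau+b}{\ell}\Big)
$$
is a non-zero holomorphic function. It is a power series in a root of $\e(\tau)$, and its order in $\e(\tau)$ is at least $\sum_{(a,b)\neq(0,0)}\ord_\phi(a/\ell)$.

The function $|\phi|({\rm Im}\,\tau)^{k/2}\exp(-2\pi M({\rm Im}\,z)^2/{\rm Im}\,\tau)$ is invariant under $SL(2,\ZZ)\ltimes\ZZ^2$, and this group permutes the points of exact order $\ell$.
Hence, $|P|({\rm Im}\,\tau)^{k(\ell^2-1)/2}$ is invariant under $SL(2,\ZZ)$.
Let $\Delta$ be the cusp form of weight $12$.
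The holomorphic function $P^{12}/\Delta^{k(\ell^2-1)}$ has an $SL(2,\ZZ)$-invariant absolute value.
By the maximum principle, it does not tend to $0$ at the cusp. Therefore,
$$
\sum_{(a,b)\neq(0,0)}\ord_\phi\Big(\frac a\ell\Big)\leq\frac{k(\ell^2-1)}{12}.
$$
We divide by $\ell^2$ and let $\ell\rightarrow\infty$.
\end{proof}

\section{The Fourier--Jacobi expansions of differential forms on $\K_t$}

In this section, $t$ is an arbitrary positive integer. We shall produce Jacobi forms of the following two types.

\begin{df}\label{type}
Let $l\geq m\geq1$ be integers and let $\phi=\sum c(n,r)\e(n\tau+rz)$ be a non-zero holomorphic Jacobi form of index $tl$.
For $v=(x,y,h)\in N$, set
$$
\mu_\phi(v)=\inf\{nx+ry+lh\mid c(n,r)\neq0\}.
$$
Suppose that $\mu_\phi(v)\geq m$ for every $v\in N\cap C$.

{\rm (1)} We say that $\phi$ is of type ${\rm I}_m$ if its weight is at most $3m$ and $\mu_\phi(v)\geq m$ for every positive root $v$.

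{\rm (2)} We say that $\phi$ is of type ${\rm II}_m$ if its weight is $m$ and $\mu_\phi(v)\geq0$ for every positive root $v$.
\end{df}

\subsection{The vanishing along the boundary and the mirrors}

Let $R$ be a smooth projective variety of dimension $2$ or $3$ with a non-zero $\theta\in H^0(R,mK_R)$.
In particular, $R$ is not uniruled.
Let $\K_t\dashrightarrow R$ be a dominant rational mapping, and let $\psi:\HH_2\dashrightarrow R$ be the induced meromorphic mapping.
Since $\psi$ is holomorphic outside a subset of codimension $2$, the pull-back $\psi^*\theta$ is a non-zero $\Gamma_t^+$-invariant holomorphic tensor on $\HH_2$.
Put $dZ=d\tau\wedge dz\wedge d\sigma$.

If $\dim R=3$, we define a holomorphic function $F$ by
$$
\psi^*\theta=F(Z)\,(dZ)^{\otimes m}.
$$
It is a modular form of weight $3m$, and $F\circ s_v=(-1)^mF$ for every positive root $v$.

If $\dim R=2$, the value of $\psi^*\theta$ at each point is the $m$-th power $\eta^{\otimes m}$ of a $2$-form $\eta$.
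For a covector $u=u_1d\tau+u_2dz+u_3d\sigma$, we define $F(Z;u)$ by
$$
(u\wedge\eta)^{\otimes m}=F(Z;u)\,(dZ)^{\otimes m}.
$$
So, $F$ is a non-zero holomorphic function on $\HH_2$ with values in the homogeneous polynomials of degree $m$ in $u$.
Each of its values is the $m$-th power of a linear form.
The invariance of $\psi^*\theta$ means
\begin{equation}\label{law}
J_\gamma(Z)^m\,F(\gamma Z;u)=F(Z;\gamma^*u)\qquad(\gamma\in\Gamma_t^+),
\end{equation}
where $\gamma^*dZ=J_\gamma\,dZ$.

In both cases, $F$ has a Fourier expansion $\sum_{\lambda\in\ZZ^3}a(\lambda)\e(\lambda\cdot Z)$, where $(n,r,l)\cdot Z=n\tau+rz+l\sigma$.
We call $\{\lambda\mid a(\lambda)\neq0\}$ the support of $F$.

\begin{lem}\label{cusp}
Let $\lambda$ be in the support of $F$. Then $\lambda\cdot v\geq m$ for $v=v_\infty$ and for every $v\in N\cap C$.
\end{lem}

\begin{proof}
We may assume that $v$ is primitive. We use the coordinates $(q_v,w_2,w_3)$ in (\ref{chart}).
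The mapping $\overline{\K}_t\dashrightarrow R$ is defined at a general point of $D_v$.
So, near a general point of $\{q_v=0\}$, the pull-back $\omega$ of a local generator of $K_R$ is a holomorphic form.

If $\dim R=3$, then $\omega$ is a holomorphic multiple of $dq_v\wedge dw_2\wedge dw_3$.
If $\dim R=2$, the uniruled surface $D_v$ does not dominate $R$. Hence, the restriction of $\omega$ to $\{q_v=0\}$ is zero, and $\omega$ is a holomorphic combination of
$$
dq_v\wedge dw_2,\qquad dq_v\wedge dw_3,\qquad q_v\,dw_2\wedge dw_3 .
$$
We have $dq_v=2\pi\sqrt{-1}\,q_v\,dw_1$.
So, in both cases, all coefficients of $\omega$ with respect to the constant frame $dw_1,dw_2,dw_3$ are divisible by $q_v$.
Therefore, $F$ is divisible by $q_v^m$. The exponent of $q_v$ in $\e(\lambda\cdot Z)$ is $\lambda\cdot v$, and the assertion follows.
\end{proof}

Taking $v=v_\infty$, we obtain the Fourier--Jacobi expansion
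\begin{equation}\label{FJ}
F=\Phi(\tau,z)\,\e(l\sigma)+(\text{higher powers of }\e(\sigma)),\qquad\Phi\neq0,\quad l\geq m.
\end{equation}

\begin{lem}\label{mirror}
Let $v=(x,y,h)$ be a positive root.
If $\dim R=3$, set $f=F$.
If $\dim R=2$, set $f=F(\,\cdot\,;u)$, where $u$ is a constant covector with $u(v)=0$.
Let $l$ be as in {\rm (\ref{FJ})}.
Then, every $\lambda=(n,r,l)$ in the support of $f$ satisfies $\lambda\cdot v\geq m$.
\end{lem}

\begin{proof}
Let $j\in\ZZ$. By Lemma \ref{refl}, the mapping $Z\mapsto s_v(Z)-jv$ belongs to $\Gamma_t^+$.
Take $y_1=\alpha_v-j$ and two independent linear forms $y_2,y_3$ vanishing at $v$ as coordinates.
Then this mapping is $(y_1,y_2,y_3)\mapsto(-y_1,y_2,y_3)$.
So, near a general point of $\{y_1=0\}$, the mapping $\psi$ is a holomorphic function of $(y_1^2,y_2,y_3)$.
If $\dim R=2$, the covector $u$ is a combination of $dy_2$ and $dy_3$.
In both cases, $f\,(dZ)^{\otimes m}$ is a holomorphic multiple of $(d(y_1^2)\wedge dy_2\wedge dy_3)^{\otimes m}$.
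Hence, $f$ vanishes to order at least $m$ along $\{\alpha_v=j\}$. Since $j$ is arbitrary, we have
$$
f=(1-\e(\alpha_v))^m\,G
$$
with an $N$-periodic holomorphic function $G$ on $\HH_2$.

The exponent of $\e(\sigma)$ in $\e(\alpha_v)$ is $x>0$.
So, $G$ contains no power of $\e(\sigma)$ lower than the $l$-th, and $f$ and $G$ have the same coefficient of $\e(l\sigma)$.
In particular, $\lambda$ is in the support of $G$.
From $f\circ s_v=(-1)^mf$ and $\alpha_v\circ s_v=-\alpha_v$, we obtain $G=\e(-m\alpha_v)\,(G\circ s_v)$.
Therefore,
$$
\lambda\circ s_v-m\alpha_v=\lambda+(\lambda\cdot v-m)\alpha_v
$$
is also in the support of $G$. Its third entry $l+(\lambda\cdot v-m)x$ is at least $l$. This gives $\lambda\cdot v\geq m$.
\end{proof}

\subsection{The leading coefficient}

Let $\lambda=(n,r,l)$ be in the support of $F$.
By Lemma \ref{cusp}, the linear form $\lambda$ is non-negative on the closure of $C$, which contains $(1,\beta,t\beta^2)$ for all $\beta\in\RR$. So,
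\begin{equation}\label{hol}
4ntl\geq r^2 .
\end{equation}

\begin{prop}\label{three}
If $\dim R=3$, then $\Phi$ in {\rm (\ref{FJ})} is a Jacobi form of weight $3m$, index $tl$ and type ${\rm I}_m$.
\end{prop}

\begin{proof}
The invariance of $\psi^*\theta$ under (\ref{jacobi}), together with (\ref{hol}), shows that $\Phi$ is a holomorphic Jacobi form of weight $3m$ and index $tl$.
The inequalities in Definition \ref{type} are given by Lemmas \ref{cusp} and \ref{mirror}.
\end{proof}

\begin{prop}\label{two}
If $\dim R=2$, then there is a Jacobi form of index $tl$ which is of type ${\rm I}_m$ or ${\rm II}_m$.
\end{prop}

\begin{proof}
We have $\Phi(\tau,z;u)=\lim_{{\rm Im}\,\sigma\rightarrow\infty}\e(-l\sigma)F(Z;u)$, and the $m$-th powers of linear forms make a closed set.
So, for each $(\tau,z)$, we can write
$$
\Phi(\tau,z;u)=(\xi_1u_1+\xi_2u_2+\xi_3u_3)^m\qquad(\xi_j\in\CC).
$$
Put $(\delta_1,\delta_2,\delta_3)=(d\tau,dz,d\sigma)$, so that $\Phi(\tau,z;\delta_j)=\xi_j^m$.
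Let $i$ be the smallest index such that
$$
\phi(\tau,z):=\Phi(\tau,z;\delta_i)
$$
is not identically zero. Then $\Phi$ does not depend on $u_j$ for $j<i$.

Let $\gamma$ be one of the transformations in (\ref{jacobi}), where we put $c\tau+d=1$ for the second one.
We have $J_\gamma=(c\tau+d)^{-3}$ and
$$
\gamma^*\delta_i=(c\tau+d)^{i-3}\delta_i+\sum_{j<i}b_j(\tau,z)\,\delta_j
$$
with holomorphic functions $b_j$.
We compare the coefficients of $\e(l\sigma)$ in (\ref{law}) for $u=\delta_i$. The terms with $j<i$ make no contribution.
With (\ref{hol}), it follows that $\phi$ is a holomorphic Jacobi form of weight $im$ and index $tl$.
By Lemma \ref{cusp}, we have $\mu_\phi\geq m$ on $N\cap C$.

Let $v=(x,y,h)$ be a positive root.
First, suppose $i=1$. By (\ref{law}), the support of $F$ is stable under $\lambda\mapsto\lambda\circ s_v=\lambda+(\lambda\cdot v)\alpha_v$.
For $\lambda=(n,r,l)$ in this support, we obtain $l+(\lambda\cdot v)x\geq l$.
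Hence, $\mu_\phi(v)\geq0$ and $\phi$ is of type ${\rm II}_m$.

Next, suppose $i=2$ or $3$. The covector $u=\delta_i-x^{-1}\delta_i(v)\,\delta_1$ vanishes at $v$.
Since $\Phi$ does not depend on $u_1$, the coefficient of $\e(l\sigma)$ in $F(Z;u)$ is $\phi$.
Lemma \ref{mirror} gives $\mu_\phi(v)\geq m$. So, $\phi$ is of type ${\rm I}_m$.
\end{proof}

\begin{thm}\label{reduction}
If $\K_t$ is not rationally connected, then for some $l\geq m\geq1$ there is a Jacobi form of index $tl$ which is of type ${\rm I}_m$ or ${\rm II}_m$.
\end{thm}

\begin{proof}
Take $R$ as in Theorem \ref{mrc}. By Propositions \ref{three} and \ref{two}, it remains to exclude the case $\dim R=1$.
In this case, $R$ has a non-zero holomorphic $1$-form.
Its pull-back to $\HH_2$ is closed, so it is equal to $dH$ for a non-constant holomorphic function $H$.
Then $\gamma\mapsto H\circ\gamma-H$ is a homomorphism $\Gamma_t\rightarrow\CC$.
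The lattice $\Gamma_t$ in $Sp(4,\RR)$ has Kazhdan's property (T), so its abelianization is finite.
Hence, $H$ is $\Gamma_t$-invariant. By the Koecher principle, $H$ is constant. This is a contradiction.
\end{proof}

\section{The mean value of the order function}

Let $\phi$ be a Jacobi form of index $tl$ as in Definition \ref{type}. By Lemma \ref{mean},
\begin{equation}\label{upper}
I(\phi)\leq\frac m4\quad(\text{type }{\rm I}_m),\qquad\qquad I(\phi)\leq\frac m{12}\quad(\text{type }{\rm II}_m).
\end{equation}
In this section, we bound $I(\phi)$ from below.
For $v=(x,y,h)\in N$ with $x>0$, the definitions give
\begin{equation}\label{node}
g_\phi\Big(\frac yx\Big)=\frac{\mu_\phi(v)-lh}{x},\qquad
\ord_\phi\Big(\frac yx\Big)=\frac{\mu_\phi(v)}{x}-\frac{l\,Q(v)}{x^2}.
\end{equation}

\subsection{The small levels}

For small levels, two positive roots are enough.

\begin{prop}\label{small}
If $t\leq56$, or if $t$ is odd and $t\leq79$, then $\K_t$ is rationally connected.
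\end{prop}

\begin{proof}
By Theorem \ref{reduction}, it suffices to contradict (\ref{upper}).
Since $g_\phi$ is concave, for $a<b$ we have
$$
\int_a^b\ord_\phi(\beta)\,d\beta\geq\frac{b-a}{2}\big(\ord_\phi(a)+\ord_\phi(b)\big)-\frac{tl(b-a)^3}{6}.
$$
Let $w,w'\geq0$ and $w+w'\leq\frac12$. We apply this to $[0,w]$ and $[\frac12-w',\frac12]$. Using $\ord_\phi\geq0$, we obtain
\begin{equation}\label{peaks}
I(\phi)\geq w\,\ord_\phi(0)+w'\,\ord_\phi\Big(\frac12\Big)-\frac{tl}{3}(w^3+w'^3).
\end{equation}
The vector $(1,0,-1)$ is a positive root. If $t$ is odd, so is $(2,1,\frac{t-1}2)$.

Let $\phi$ be of type ${\rm I}_m$. By (\ref{node}), we have $\ord_\phi(0)\geq m+l$, and $\ord_\phi(\frac12)\geq\frac m2+\frac l4$ for odd $t$.
If $t\leq56$, the choice $(w,w')=(\frac3{16},0)$ gives
$$
I(\phi)\geq\frac{3}{16}m+\frac{33}{512}l\geq\frac{129}{512}m>\frac m4 .
$$
If $t\leq79$ is odd, the choice $(w,w')=(\frac16,\frac1{10})$ gives
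$$
I(\phi)\geq\frac{13}{60}m+\Big(\frac16+\frac1{40}-\frac{79}{3}\Big(\frac1{216}+\frac1{1000}\Big)\Big)l>\frac{13}{60}m+\frac1{30}l\geq\frac m4 .
$$

Let $\phi$ be of type ${\rm II}_m$. Then $\ord_\phi(0)\geq l$, and $\ord_\phi(\frac12)\geq\frac l4$ for odd $t$.
If $t\leq56$, the choice $(\frac19,0)$ gives $I(\phi)\geq\frac{187}{2187}l>\frac m{12}$.
If $t\leq79$ is odd, the choice $(\frac19,\frac1{18})$ gives $I(\phi)\geq\frac{41}{486}l>\frac m{12}$.
\end{proof}

\subsection{A criterion for prime levels}

From now on, let $t=p$ be a prime.
Let $S=\{0=\beta_0<\beta_1<\cdots<\beta_s=\frac12\}$ be a set of reduced fractions $\beta_i=y_i/x_i$ with $0<x_i<p$. Set
\begin{equation}\label{hc}
h_i=\Big\lceil\frac{py_i^2-1}{x_i}\Big\rceil,\qquad v_i=(x_i,y_i,h_i),\qquad c_i=\frac{\beta_{i+1}-\beta_{i-1}}{x_i},
\end{equation}
where $\beta_{-1}=0$ and $\beta_{s+1}=\frac12$.
The number $Q(v_i)=x_ih_i-py_i^2$ lies in $[-1,x_i-2]$.
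If $py_i^2\equiv1\pmod{x_i}$, then $Q(v_i)=-1$ and $v_i$ is a positive root.
Otherwise, $x_i>1$ and $Q(v_i)\geq0$. In this case $Q(v_i)\neq0$, because $py_i^2$ is prime to $x_i$. So, $v_i\in C$.
We define
$$
A(S)=\sum_{i=0}^sc_i,\qquad
A'_p(S)=\sum_{py_i^2\not\equiv1\ ({\rm mod}\ x_i)}c_i,\qquad
B_p(S)=\frac p{12}-\sum_{i=0}^sc_ih_i .
$$

\begin{lem}\label{lower}
If $\phi$ is of type ${\rm I}_m$, then $I(\phi)\geq mA(S)+lB_p(S)$.
If the equality holds, then $\mu_\phi(v_i)=m$ for all $i$ and $g_\phi$ is affine on each $[\beta_i,\beta_{i+1}]$.
If $\phi$ is of type ${\rm II}_m$, then $I(\phi)\geq mA'_p(S)+lB_p(S)$.
\end{lem}

\begin{proof}
The integral of the concave function $g_\phi$ is at least its trapezoidal sum, with equality only if $g_\phi$ is affine on each interval.
By (\ref{concave}) and (\ref{node}),
$$
I(\phi)=\frac{pl}{12}+2\int_0^{1/2}g_\phi(\beta)\,d\beta
\geq\frac{pl}{12}+\sum_{i=0}^s(\beta_{i+1}-\beta_{i-1})g_\phi(\beta_i)
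=lB_p(S)+\sum_{i=0}^sc_i\,\mu_\phi(v_i).
$$
All $c_i$ are positive. So, the assertions follow from Definition \ref{type}.
\end{proof}

\begin{thm}\label{criterion}
Suppose that there are sets $S$ and $S'$ as above such that
\begin{align}
B_p(S)\geq0,&\qquad A(S)+B_p(S)>\frac14,\label{c1}\\
B_p(S')\geq0,&\qquad A'_p(S')+B_p(S')>\frac1{12}.\label{c2}
\end{align}
Then $\K_p$ is rationally connected.
\end{thm}

\begin{proof}
Recall that $l\geq m$. By Lemma \ref{lower}, the condition (\ref{c1}) gives $I(\phi)>\frac m4$ for every $\phi$ of type ${\rm I}_m$, and (\ref{c2}) gives $I(\phi)>\frac m{12}$ for every $\phi$ of type ${\rm II}_m$.
By (\ref{upper}), there is no Jacobi form of either type. Now, we apply Theorem \ref{reduction}.
\end{proof}

\section{The birational classification of $\K_p$}

Let $S_0$ be the set of the $17$ reduced fractions in $[0,\frac12]$ with denominators at most $10$. We also use
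\begin{align*}
S_1&=S_0\cup\{\tfrac2{11},\tfrac4{11},\tfrac5{11}\},&
S_2&=S_1\cup\{\tfrac1{14},\tfrac1{11}\},\\
S_3&=S_0\cup\{\tfrac2{11},\tfrac3{14},\tfrac3{11},\tfrac4{11},\tfrac5{12}\},&
S_4&=S_0\cup\{\tfrac1{11},\tfrac2{11},\tfrac4{11}\}.
\end{align*}
Put $L=27720$. Then
$$
\frac L4=6930,\qquad\frac L{12}=2310 .
$$
For these five sets, the numbers $Lc_i$ are integers. They do not depend on $p$, and they are listed in Table \ref{weights}.
All calculations below are exact.

\begin{table}[ht]
\centering
{\small\setlength{\tabcolsep}{4.5pt}
\begin{tabular}{l*{13}{r}}
\toprule
$\beta_i$&$0$&$\frac1{14}$&$\frac1{11}$&$\frac1{10}$&$\frac19$&$\frac18$&$\frac17$&$\frac16$&$\frac2{11}$&$\frac15$&$\frac3{14}$&$\frac29$&$\frac14$\\
\midrule
$S_0$&2772&&&308&77&110&165&264&&308&&154&440\\
$S_1$&2772&&&308&77&110&165&180&84&224&&154&440\\
$S_2$&1980&180&72&56&77&110&165&180&84&224&&154&440\\
$S_3$&2772&&&308&77&110&165&180&84&180&44&110&350\\
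$S_4$&2520&&252&56&77&110&165&180&84&224&&154&440\\
\midrule
$\beta_i$&$\frac3{11}$&$\frac27$&$\frac3{10}$&$\frac13$&$\frac4{11}$&$\frac38$&$\frac25$&$\frac5{12}$&$\frac37$&$\frac49$&$\frac5{11}$&$\frac12$&$LA(S)$\\
\midrule
$S_0$&&198&132&693&&231&297&&176&220&&770&7315\\
$S_1$&&198&132&588&105&126&297&&176&80&140&630&6986\\
$S_2$&&198&132&588&105&126&297&&176&80&140&630&6194\\
$S_3$&90&108&132&588&105&126&231&66&110&220&&770&6926\\
$S_4$&&198&132&588&105&126&297&&176&220&&770&6874\\
\bottomrule
\end{tabular}}
\caption{The integers $Lc_i$ and their sums. A blank means that the fraction is not in the set.}\label{weights}
\end{table}

\begin{lem}\label{calc}
For every $p\in\mathcal{P}$ with $p\geq83$, the conditions {\rm (\ref{c1})} and {\rm (\ref{c2})} hold for
$$
(S,S')=
\begin{cases}
(S_1,S_1)&(p=179,191),\\
(S_0,S_2)&(p=193,211,229,241),\\
(S_0,S_0)&(\text{otherwise}).
\end{cases}
$$
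\end{lem}

\begin{proof}
From (\ref{hc}) and Table \ref{weights}, we calculate $LB_p=2310p-\sum(Lc_i)h_i$ and $LA'_p$.
The results are in Table \ref{values}.

For example, take $p=241$ and $S_2$. In the increasing order of $\beta_i$, the integers $h_i$ are
\begin{gather*}
-1,\ 18,\ 22,\ 24,\ 27,\ 30,\ 35,\ 40,\ 88,\ 48,\ 107,\\
60,\ 138,\ 217,\ 80,\ 351,\ 271,\ 193,\ 310,\ 429,\ 548,\ 120 .
\end{gather*}
So, $LB_{241}(S_2)=556710-556094=616$.
The congruence $241y_i^2\equiv1\pmod{x_i}$ holds exactly for
$\beta_i=0,\frac1{10},\frac18,\frac16,\frac15,\frac29,\frac14,\frac13,\frac38,\frac12$.
The other twelve fractions give $LA'_{241}(S_2)=1706$.

Every value of $B_p$ in Table \ref{values} is positive.
Since $LA(S_0)$ and $LA(S_1)$ are larger than $6930$, we have (\ref{c1}).
For the set $S'$ in the statement, the table shows $LA'_p(S')+LB_p(S')>2310$. This is (\ref{c2}).
\end{proof}

\begin{table}[ht]
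\centering
{\small\setlength{\tabcolsep}{4.5pt}
\begin{tabular}{l*{11}{r}}
\toprule
$p$&83&89&97&101&103&107&109&113&127&131&137\\
$LB_p(S_0)$&517&1386&1474&1166&1100&209&1606&583&759&451&330\\
$LA'_p(S_0)$&3773&2563&1881&2717&2596&3575&1694&2827&2574&3157&2816\\
\midrule
$p$&139&149&151&157&163&181&193&199&211&229&241\\
$LB_p(S_0)$&968&484&946&572&55&671&176&264&33&66&44\\
$LA'_p(S_0)$&2167&2706&1870&2156&2541&1683&1639&2310&1815&1727&1265\\
\bottomrule
\end{tabular}

\vspace{3mm}
\begin{tabular}{lrr}
\toprule
$p$&179&191\\
$LB_p(S_1)$&10&69\\
$LA'_p(S_1)$&2895&2714\\
\bottomrule
\end{tabular}
\qquad
\begin{tabular}{lrrrr}
\toprule
$p$&193&211&229&241\\
$LB_p(S_2)$&608&498&603&616\\
$LA'_p(S_2)$&1884&2111&1762&1706\\
\bottomrule
\end{tabular}}
\caption{The values of $LB_p$ and $LA'_p$.}\label{values}
\end{table}

\begin{thm}\label{main}
For a prime $p$, the following conditions are equivalent.

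{\rm (1)} $\K_p$ is rationally connected.

{\rm (2)} $\K_p$ is uniruled.

{\rm (3)} $p_g(\K_p)=0$.

{\rm (4)} $p\leq163$ or $p\in\{179,181,191,193,199,211,229,241\}$.
\end{thm}

\begin{proof}
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ hold for every threefold, and $(3)\Rightarrow(4)$ is (\ref{pg}).
Assume (4). If $p\leq79$, we have (1) by Proposition \ref{small}.
If $p\geq83$, we have (1) by Lemma \ref{calc} and Theorem \ref{criterion}.
\end{proof}

\begin{rem}
{\rm Let $H$ and $T$ be the class number and the type number of the non-principal genus of binary quaternion Hermitian lattices of discriminant $p$.
By \cite{Ibu1}, we have $\dim S_3(\Gamma_p^+)=H-T$. So, $\K_p$ is rationally connected if and only if $H=T$.
The supersingular locus in the moduli space of principally polarized Abelian surfaces in characteristic $p$ has $H$ irreducible components, and $2T-H$ of them are defined over $\mathbb{F}_p$ (see \cite{Ibu2}).
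Hence, $\K_p$ is rationally connected exactly when all of these components are defined over $\mathbb{F}_p$. This is parallel to Ogg's theorem.}
\end{rem}

For the first two primes outside $\mathcal{P}$, our estimate becomes an equality.

\begin{thm}\label{zero}
For $p=167$ and $p=173$, all plurigenera of $\K_p$ are equal to $1$.
In particular, $\K_p$ has Kodaira dimension $0$.
\end{thm}

\begin{proof}
Take $S=S_3$ for $p=167$ and $S=S_4$ for $p=173$. From Table \ref{weights},
\begin{align*}
LA(S_3)&=6926,& LB_{167}(S_3)&=385770-385766=4,\\
LA(S_4)&=6874,& LB_{173}(S_4)&=399630-399574=56 .
\end{align*}
In both cases, $B_p(S)>0$ and $A(S)+B_p(S)=\frac14$.

Let $R$ be a smooth projective model of $\K_p$ and let $\theta\in H^0(R,mK_R)$ be non-zero.
Let $F=\sum a(\lambda)\e(\lambda\cdot Z)$ and $\Phi$ be as in Section 2.
By Proposition \ref{three}, Lemma \ref{lower} and (\ref{upper}),
$$
\frac m4\geq I(\Phi)\geq mA(S)+lB_p(S)\geq\frac m4 .
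$$
So, $l=m$ and the equality holds in Lemma \ref{lower}.
Hence, $g_\Phi$ is affine on $[0,\beta_1]$ and $\mu_\Phi(v_0)=\mu_\Phi(v_1)=m$.
Here, $v_0=(1,0,-1)$, while $v_1=(10,1,17)$ for $p=167$ and $v_1=(11,1,16)$ for $p=173$.
By (\ref{node}), we obtain
$$
g_\Phi(\beta)=2m-\rho m\beta\qquad(0\leq\beta\leq\beta_1),
$$
where $\rho=36$ for $p=167$ and $\rho=37$ for $p=173$.
The function $g_\Phi$ is the minimum of the countably many affine functions $n+r\beta$ with $a(n,r,m)\neq0$.
One of them agrees with $g_\Phi$ at two points of $[0,\beta_1]$. Therefore, $a(2m,-\rho m,m)\neq0$.

This shows that the linear form $\theta\mapsto a(2m,-\rho m,m)$ on $H^0(R,mK_R)$ is injective. So, $h^0(R,mK_R)\leq1$.
On the other hand, (\ref{pg}) gives $h^0(R,mK_R)\geq1$ for all $m\geq1$.
\end{proof}

\begin{rem}
{\rm The above calculation can be compared with the known canonical forms.
By \cite{GPY} and \cite{GW}, their leading Fourier--Jacobi coefficients are the theta blocks
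$$
\eta^{-15}\vartheta_1^4\vartheta_2^5\vartheta_3^3\vartheta_4^3\vartheta_5^2\vartheta_6^2\vartheta_7\vartheta_8\quad(p=167),\qquad
\eta^{-15}\vartheta_1^4\vartheta_2^4\vartheta_3^3\vartheta_4^4\vartheta_5^2\vartheta_6^2\vartheta_7\vartheta_8\quad(p=173),
$$
where $\eta$ is the Dedekind eta function, $\vartheta$ is the odd Jacobi theta function and $\vartheta_a=\vartheta(\tau,az)$.
Up to sign, their expansions begin with $\e(2\tau-36z)$ and $\e(2\tau-37z)$. These are the exponents found in the proof of Theorem \ref{zero}.}
\end{rem}

\begin{thebibliography}{99}

\bibitem{AMRT} A. Ash, D. Mumford, M. Rapoport and Y.-S. Tai, \emph{Smooth Compactifications of Locally Symmetric Varieties}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem{Ba} I. Barros, A simple criterion for the uniruledness of an orthogonal modular variety, arXiv:2503.16201.

\bibitem{BPY} J. Breeding II, C. Poor and D. S. Yuen, Computations of spaces of paramodular forms of general level, J. Korean Math. Soc. \textbf{53} (2016).

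\bibitem{Ca} F. Campana, Connexit\'e rationnelle des vari\'et\'es de Fano, Ann. Sci. \'Ecole Norm. Sup. \textbf{25} (1992).

\bibitem{EZ} M. Eichler and D. Zagier, \emph{The Theory of Jacobi Forms}, Progr. Math. \textbf{55}, Birkh\"auser, 1985.

\bibitem{Fr} E. Freitag, \emph{Siegelsche Modulfunktionen}, Springer, 1983.

\bibitem{GHSt} T. Graber, J. Harris and J. Starr, Families of rationally connected varieties, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{Gr} V. Gritsenko, Irrationality of the moduli spaces of polarized abelian surfaces, Internat. Math. Res. Notices (1994), no. 6.

\bibitem{GH1} V. Gritsenko and K. Hulek, Minimal Siegel modular threefolds, Math. Proc. Cambridge Philos. Soc. \textbf{123} (1998); arXiv:alg-geom/9506017.

\bibitem{GH2} V. Gritsenko and K. Hulek, Uniruledness of orthogonal modular varieties, J. Algebraic Geom. \textbf{23} (2014); arXiv:1202.3361.

\bibitem{GHSa} V. Gritsenko, K. Hulek and G. K. Sankaran, The Kodaira dimension of the moduli of $K3$ surfaces, Invent. Math. \textbf{169} (2007).

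\bibitem{GPY} V. Gritsenko, C. Poor and D. S. Yuen, Antisymmetric paramodular forms of weights 2 and 3, arXiv:1609.04146.

\bibitem{GSZ} V. Gritsenko, N.-P. Skoruppa and D. Zagier, Theta blocks, arXiv:1907.00188.

\bibitem{GW} V. Gritsenko and H. Wang, Antisymmetric paramodular forms of weight 3, Sb. Math. \textbf{210} (2019); arXiv:1906.09869.

\bibitem{GP} M. Gross and S. Popescu, The moduli space of $(1,11)$-polarized abelian surfaces is unirational, Compositio Math. \textbf{126} (2001); Calabi--Yau threefolds and moduli of abelian surfaces I, Compositio Math. \textbf{127} (2001).

\bibitem{Ibu1} T. Ibukiyama, Dimensions of paramodular forms and compact twist modular forms with involutions, arXiv:2208.13578.

\bibitem{Ibu2} T. Ibukiyama, Type numbers of quaternion hermitian forms and supersingular abelian varieties, Osaka J. Math. \textbf{55} (2018).

\bibitem{Ko} J. Koll\'ar et al., \emph{Flips and Abundance for Algebraic Threefolds}, Ast\'erisque \textbf{211} (1992).

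\bibitem{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, Rationally connected varieties, J. Algebraic Geom. \textbf{1} (1992).

\bibitem{LW} J. Li and H. Wang, On the vanishing order of Jacobi forms at infinity, arXiv:2506.16083.

\bibitem{Ogg} A. Ogg, Automorphismes de courbes modulaires, S\'eminaire Delange--Pisot--Poitou \textbf{16} (1974/75), exp. 7.

\bibitem{Tai} Y.-S. Tai, On the Kodaira dimension of the moduli space of abelian varieties, Invent. Math. \textbf{68} (1982).

\end{thebibliography}
\end{document}
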